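\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Fb}{{\mathbf F}}
\newcommand{\Gb}{{\mathbf G}}
\newcommand{\Tb}{{\mathbf T}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Fc}{{\mathcal F}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title[Words of primitivity rank at least three]{Larsen's question for words of primitivity rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

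\begin{document}

\begin{abstract}
Let $\omega$ be an element of a free group which has primitivity rank at least three, that is, which is primitive in every two-generated subgroup containing it. We show that the word map of $\omega$ is surjective on $SU(n)$ for all large $n$, and indeed on every compact connected simple Lie group of large rank. This answers Larsen's question for such words, however deep they lie in the derived series. The proof applies Got\^{o}'s method to covers of the presentation complex of $\omega$ with the least possible second Betti number, which we construct in every large degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Fb$ be the free group with basis $x_1,\dots,x_d$. By substitution, each $\omega\in\Fb$ defines a word map $\omega\colon\Gb^d\to\Gb$ on every group $\Gb$. In 2008 Larsen asked whether, for fixed $\omega\neq 1$, this map is onto $SU(n)$ once $n$ is large. The question is recorded in \cite{ET}, where it is phrased for $d=2$. The purpose of this article is to give a positive answer for all words which cannot be reduced to two variables, in a sense made precise below.

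The subject starts with the theorem of T\^{o}yama and Got\^{o} \cite{Toyama,Goto} that every element of $SU(n)$ is a commutator. Borel \cite{Borel} proved that non-trivial word maps on simple algebraic groups are dominant. On a fixed group $SU(n)$, however, Thom \cite{Thom} found non-trivial words with arbitrarily small image, so that $n$ has to be large in terms of $\omega$.

Write $\Fb^{(k)}$ for the $k$-th derived subgroup. Words outside $\Fb^{(1)}$ are surjective on all compact connected Lie groups, because power maps are. Elkasapy and Thom \cite{ET} extended Got\^{o}'s argument to two-letter words outside $\Fb^{(2)}$, and obtained surjectivity on $SU(n)$ whenever $n$ has no small prime factor. Klyachko and Thom \cite{KT} developed a topological approach for words outside $[\Fb,\Fb^{(1)}]$. For arbitrary non-trivial words, Hui, Larsen and Shalev \cite{HLS} showed that in large rank every element is a product of two values, and Schneider and Thom \cite{ST} showed that the image becomes dense in the normalized rank metric.

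Our hypothesis does not involve the derived series. An element of a free group is primitive if it belongs to a basis. Following Puder \cite{Puder1}, the \emph{primitivity rank} $\pi(\omega)$ is the least rank of a subgroup of $\Fb$ which contains $\omega$ as a non-primitive element, and is $\infty$ if there is no such subgroup. It can be computed algorithmically. Thus $\pi(\omega)\geq3$ means that $\omega$ is non-trivial, is not a proper power, and is not of the form $\omega_0(u,v)$ with $u,v\in\Fb$ non-commuting and $\omega_0$ a non-primitive word in two letters. We prove the following.

\begin{thm}\label{main}
Let $\omega\in\Fb$ with $\pi(\omega)\geq 3$. There is $r\in\Nb$ such that $\omega\colon\Gb^d\to\Gb$ is surjective for every compact connected simple Lie group $\Gb$ of rank at least $r$. In particular, $\omega$ is surjective on $SU(n)$, $Sp(n)$ and $Spin(n)$ for all large $n$.
\end{thm}

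The same then holds for the non-trivial powers of $\omega$. The theorem contains the width two theorem of \cite{HLS} for compact groups, see Example \ref{product}. It does not apply to non-primitive words in two letters, so it complements the theorem of \cite{ET} and does not contain it. With three or more letters the excluded words are exponentially rare at every depth.

\begin{cor}\label{generic}
Let $d\geq3$ and $k\in\Nb$. Among the elements of $\Fb^{(k)}$ of length at most $\ell$, the proportion for which the conclusion of Theorem \ref{main} fails tends to zero exponentially in $\ell$.
\end{cor}

Got\^{o}'s method reduces Theorem \ref{main} to a statement about one-relator groups, and most of our work goes into this statement. Let $X$ be the presentation complex of $\Gamma=\Fb/\langle\!\langle\omega\rangle\!\rangle$. If $\omega\in\Fb^{(1)}$, then the sum of all $2$-cells of a finite cover of $X$ is a cycle, so the second Betti number $b_2$ of the cover is at least one.

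\begin{thm}\label{covers}
Let $\omega\in\Fb^{(1)}$ with $\pi(\omega)\geq3$. For every sufficiently large $n$, the complex $X$ has a connected cover of degree $n$ with $b_2=1$.
\end{thm}

We remove unwanted $2$-cycles by cutting a cover along pairs of isomorphic walls and regluing crosswise. This requires walls which detect all cycles. We find them using the uniform negative immersions theorem of Louder and Wilton. It also requires covers in which the walls are homologically independent, so that regluing creates no new cycles. These come from a virtual free-by-cyclic structure on $\Gamma$ and from Jaikin-Zapirain's theorem on compressed subgroups of free groups.

Section \ref{prel} recalls Got\^{o}'s method and states the results we quote. Both theorems are proved at the end of Section \ref{mainsec}. Section \ref{families} treats some families of words, proves Corollary \ref{generic}, and lists open problems.

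\section{Preliminaries and known results}\label{prel}

\subsection{The presentation complex}

In this section and the next we fix $\omega\in\Fb^{(1)}$ with $\pi(\omega)\geq3$. We may assume that $\omega$ is cyclically reduced and involves every generator, since an unused generator can be made to act trivially on any cover. As $\omega$ is not a proper power, $X$ is aspherical and $\Gamma$ is torsion-free \cite{Lyndon}. For $G\leq\Gamma$ we write $X_G=G\backslash\widetilde X$ for the corresponding cover and $\rk G$ for the least number of generators. Covers need not be connected.

Homology has real coefficients unless others are indicated. For a finite right $G$-set $\Omega$ we abbreviate $H_*(G;\Rb\Omega)$ to $H_*(G;\Omega)$. A \emph{cycle} on a cover of $X$ is a real cellular $2$-chain, possibly of infinite support, with zero boundary. On a finite cover $Z$ the cycles form $H_2(Z)$. The cycle with all coefficients equal to one is denoted by $\one$.

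\subsection{Got\^{o}'s method}

Let $\Gb$ be a compact connected Lie group with maximal torus $\Tb$, and let $\mathfrak t$ be the Lie algebra of $\Tb$. The next lemma is the mechanism behind \cite{Goto} and \cite{ET}. For $SU(n)$, its cohomological form is due to Schneider and Thom \cite{ST}.

\begin{lem}\label{goto}
Let $\theta$ be a homomorphism from $\Gamma$ to the Weyl group of $\Gb$, and regard $\mathfrak t$ as a $\Gamma$-module through $\theta$. If $H_2(X;\mathfrak t)=0$, then $\omega$ is surjective on $\Gb$.
\end{lem}

\begin{proof}
Lift $\theta(x_i)$ to an element $n_i$ of the normalizer of $\Tb$. Then $\omega(n_1,\dots,n_d)\in\Tb$, and for $h_1,\dots,h_d\in\mathfrak t$ we have
\[
\omega(e^{h_1}n_1,\dots,e^{h_d}n_d)=\exp\Big(\sum_i\theta\Big(\frac{\partial\omega}{\partial x_i}\Big)h_i\Big)\,\omega(n_1,\dots,n_d),
\]
where $\partial\omega/\partial x_i$ are the Fox derivatives. The linear map inside the exponential is the coboundary $C^1(X;\mathfrak t)\to C^2(X;\mathfrak t)$. It is onto, since $\mathfrak t$ is self-dual and $H_2(X;\mathfrak t)=0$. So the image of $\omega$ contains $\Tb$ and all its conjugates.
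\end{proof}

\subsection{Results from the literature}

By \cite{LW1}, the condition $\pi(\omega)\geq3$ is equivalent to $X$ having negative immersions. The following combines Theorems C and 6.3 of \cite{LW2}.

\begin{thm}[Louder--Wilton]\label{lw}
There is a constant $C$ with the following property. If $G\leq\Gamma$ is finitely generated, non-cyclic and freely indecomposable, then there is a combinatorial immersion $K\to X_G$ inducing an isomorphism on $\pi_1$, where $K$ is a connected union of at most $C\rk G$ closed $2$-cells.
\end{thm}

\begin{cor}\label{support}
If $G\leq\Gamma$ is finitely generated, then there is a set of at most $C\rk G$ two-cells of $X_G$ which supports all of $H_2(X_G)$.
\end{cor}

\begin{proof}
By Grushko's theorem we may treat the freely indecomposable factors of $G$ separately. For a non-cyclic factor, $H_2(K)$ maps onto its second homology.
\end{proof}

Kielak and Linton \cite[Corollary 1.4]{KL}, building on \cite{Linton1}, proved that $\Gamma$ is virtually free-by-cyclic. Here the free kernel need not be finitely generated. Combined with the description of finitely generated free-by-cyclic groups in \cite[Theorem 4.1]{Linton2}, this reads as follows.

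\begin{thm}[Kielak--Linton, Linton]\label{hnn}
There is a normal subgroup $\Gamma_1$ of finite index in $\Gamma$ which is an HNN extension of a finitely generated free group $V$, with stable letter $t$, such that both associated subgroups $E$ and $tEt^{-1}$ are free factors of $V$.
\end{thm}

Define $\varphi\colon\Gamma_1\to\Zb$ by $\varphi(t)=1$ and $\varphi(V)=0$. Put $N=\ker\varphi$ and $\Gamma_L=\varphi^{-1}(L\Zb)$. With $V_i=t^iVt^{-i}$ and $E_i=t^iEt^{-i}$ we have
\[
N=\cdots *_{E_0}V_0*_{E_1}V_1*_{E_2}\cdots .
\]
For $a<b$, the group $N_{[a,b]}=\langle V_a,\dots,V_{b-1}\rangle$ is free of finite rank, contains each of $E_a,\dots,E_b$ as a free factor, and is a free factor of the free group $N$. For any $N_{[a,b]}$-module $M$ we can therefore regard the groups $H_1(E_i;M)$ as subgroups of $H_1(N_{[a,b]};M)$. The Mayer--Vietoris sequence of the splitting over $E_i$ gives
\begin{equation}\label{between}
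H_1(E_a;M)\cap H_1(E_b;M)\subset H_1(E_i;M),\qquad a\leq i\leq b.
\end{equation}
Moreover, $\Gamma_{b-a}$ is the HNN extension of $N_{[a,b]}$ in which $t^{b-a}$ conjugates $E_a$ to $E_b$. Hence $b_2(\Gamma_L)\leq\rk E$ for all $L$. We fix $m$ such that $b_2(\Gamma_m)$ is maximal. Pulling back cycles is injective, so for $m\mid L$ every cycle on $X_{\Gamma_L}$ is pulled back from $X_{\Gamma_m}$.

Let $\Dc$ be the division closure of $\mathbb Q\Gamma_1$ in its algebra of affiliated operators. It is a division ring by Linnell's theorem \cite{Linnell}. We use it through \cite[Corollary 1.2]{Jaikin} and the approximation theorem of \cite{Lueck}.

\begin{thm}[Jaikin-Zapirain]\label{jaikin}
Let $G\leq N$ be finitely generated and not contained in a subgroup of $N$ of smaller rank. Then $H_1(G;\Dc)\to H_1(N;\Dc)$ is injective.
\end{thm}

\begin{thm}[L\"uck]\label{lueck}
Let $W\leq N$, and let $(W_j)$ be a descending chain of normal subgroups of finite index in $W$ with trivial intersection. If a matrix over $\Zb W$ is injective over $\Dc$, then its kernel over $\Rb[W/W_j]$ has dimension $o([W:W_j])$.
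\end{thm}

Finally, we need a combinatorial fact. It follows from a theorem of Aharoni and Berger \cite[Theorem 4.5]{AB}. We include a direct proof, which adapts an argument of Haxell \cite{Haxell}.

\begin{lem}\label{basis}
Let a finite family of vectors in a finite-dimensional space be the vertex set of a graph with degrees at most $\Delta$, where $\Delta\geq1$. Suppose that, for every $j$, each subspace of codimension $j$ misses at least $2\Delta j$ members of the family. Then the family contains a basis with no two members adjacent.
\end{lem}

\begin{proof}
Let $I$ be a linearly independent subfamily of largest size with no two members adjacent, and suppose that it does not span. We choose members $u_1,u_2,\dots$ and let $Y_i$ be the set of neighbours of $u_i$ in $I$. We require that $u_i$ lies outside the span of $I\setminus\bigcup_{j<i}Y_j$ and has no neighbour in $\bigcup_{j<i}(\{u_j\}\cup Y_j)$. Then $u_i\notin I$, and the $Y_i$ are disjoint. If $Y_1,\dots,Y_{i-1}$ are non-empty, of total size $s$, the first requirement leaves at least $2\Delta(s+1)$ candidates and the second excludes at most $2\Delta s$. So we can continue until $Y_k=\emptyset$ for some $k$.

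Choose $I$ and the sequence so that $(|Y_1|,\dots,|Y_k|)$ is lexicographically least. By maximality, $u_k$ lies in the span of $I$. Let $j<k$ be least such that the expansion of $u_k$ involves some $y\in Y_j$, and replace $y$ by $u_k$ in $I$. The sequence $u_1,\dots,u_j$ still satisfies the requirements, the sets $Y_1,\dots,Y_{j-1}$ are unchanged, and $Y_j$ has become smaller. This is a contradiction.
\end{proof}

\section{The main result}\label{mainsec}

\subsection{Walls}

Let $R=\Gamma_1^{(2)}$ and $B=\Gamma/R$. Since $\Gamma_1^{(1)}\leq N$, the groups $\Gamma_1^{(1)}$ and $R$ are free. In particular, $X_R$ carries no non-zero cycle of finite support. The vertices of $X_R$, and also its $2$-cells, are indexed by $B$, which acts on the left by deck transformations. The group $B$ is finitely generated and virtually metabelian. It is therefore amenable, and residually finite by P.~Hall's theorem \cite{Hall}.

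\begin{lem}\label{sylow}
Let $p$ be a prime and $\Sigma\subset B\setminus\{1\}$ a finite set. There is a finite transitive right $B$-set, of cardinality prime to $p$, on which no element of $\Sigma$ has a fixed point.
\end{lem}

\begin{proof}
First, $B$ is torsion-free. Indeed, if $g\in\Gamma$ has finite order in $B$, then $P=\langle g,\Gamma_1^{(1)}\rangle$ is torsion-free and virtually free, hence free by the Stallings--Swan theorem. The quotient of a free group by the commutator subgroup of a normal subgroup is torsion-free \cite{Higman}. So $P/R$ is torsion-free and $g\in R$.

Let $M=\Gamma_1/R$. Each $g\in\Sigma$ has a power $h\in M$ which either has infinite order in $M/M^{(1)}$ or is a non-trivial element of the free abelian group $M^{(1)}$. In the second case, $h$ has order $p'$ in the residually finite group $M/(M^{(1)})^{p'}$ for all large primes $p'$. In both cases $B$ has a finite quotient in which the order of $g$ is not a power of $p$. Take one finite quotient which works for all $g\in\Sigma$, and act on the cosets of a Sylow $p$-subgroup.
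\end{proof}

For a finite set $P$ of vertices of $X_R$ we define a region $\mathcal N(P)\subset X_R$ cell by cell, viewing each $2$-cell as a polygon. If all corners lie in $P$, we take the whole cell. Otherwise, for each maximal run of consecutive corners in $P$, we take a thin standard collar of the corresponding boundary path, extended by one third of an edge at both ends. The frontier of $\mathcal N(P)$ is a finite graph which meets the $2$-cells in disjoint arcs and has a product neighbourhood. Disjoint sets $P$ give disjoint regions.

\begin{definition}
A \emph{wall} is a component $\tau$ of the frontier of some $\mathcal N(P)$, cooriented outwards. It has \emph{size at most $\rho$} if $P$ can be chosen of diameter at most $\rho$. We write $G_\tau\leq R$ for the image of $\pi_1(\tau)$. A \emph{copy} of $\tau$ in a cover $Z$ of $X$ is an injective lift $\iota\colon\tau\to Z$ of the projection $\tau\to X$.
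\end{definition}

Up to translation there are only finitely many walls of size at most $\rho$. A copy $\iota$ of $\tau$ in $Z$ has a product neighbourhood and induces a map $\iota_*\colon H_1(G_\tau)\to H_1(Z)$. A cycle $z$ on $Z$ cuts out a $1$-cycle $z\cap\tau$ on $\tau$, in which each arc receives the coefficient of the cell containing it. We denote its class by $\Phi_\iota(z)\in H_1(G_\tau)$. For the inclusion $\tau\subset X_R$ we write $\Phi_\tau$.

Given two disjoint copies of a wall in $Z$, we can cut along both and glue the positive side of each to the negative side of the other. We call this \emph{regluing}. If $Z$ is a finite cover of $X$, the result is a cover of the same degree.

\begin{lem}\label{reglue}
Let $Z$ be a finite cover of $X$. For $1\leq j\leq k$ let $\iota_j,\iota_j'$ be copies of a wall $\tau_j$ in $Z$, with all $2k$ images disjoint. Let $Z^*$ be obtained by regluing along these pairs. If
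\[
\sum_j(\iota_{j*}-\iota'_{j*})\colon\ \bigoplus_jH_1(G_{\tau_j})\longrightarrow H_1(Z)
\]
is injective, then
\[
b_2(Z^*)=\dim\{z\in H_2(Z)\mid\Phi_{\iota_j}(z)=\Phi_{\iota_j'}(z)\text{ for all }j\}.
\]
\end{lem}

\begin{proof}
Cutting along the walls decomposes the fundamental groups of the components of $Z$, and of $Z^*$, as graphs of groups. The edge groups are the $G_{\tau_j}$. The vertex groups $G_v$ are the images of the fundamental groups of the complementary pieces. These images can be computed in $\Gamma$, so they are the same for $Z$ and $Z^*$.

Put $A=\bigoplus_jH_1(G_{\tau_j})$. Let $\alpha_\pm,\alpha'_\pm\colon A\to\bigoplus_vH_1(G_v)$ be induced by the two sides of the $\iota_j$ and of the $\iota_j'$. The covers are aspherical and the edge groups are free, so there is an exact sequence
\[
0\to\bigoplus_vH_2(G_v)\to H_2(Z)\xrightarrow{(\Phi_\iota,\Phi_{\iota'})}A\oplus A\xrightarrow{\ \delta\ }\bigoplus_vH_1(G_v)\to H_1(Z),
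\]
and a similar one for $Z^*$ with a map $\delta^*$. Here
\begin{align*}
\delta(a,a')&=(\alpha_+-\alpha_-)a+(\alpha'_+-\alpha'_-)a',\\
\delta^*(a,a')&=(\alpha_+-\alpha'_-)a+(\alpha'_+-\alpha_-)a'=\delta(a,a')+(\alpha_--\alpha'_-)(a-a').
\end{align*}
If $\delta^*(a,a')=0$, then $(\alpha_--\alpha_-')(a-a')$ lies in the image of $\delta$ and so vanishes in $H_1(Z)$. By hypothesis $a=a'$. Thus $\ker\delta^*$ is the intersection of $\ker\delta$ with the diagonal, which gives the formula.
\end{proof}

A cycle on $X_R$ is \emph{periodic} if it is invariant under a subgroup of finite index in $B$. The next lemma says that walls of bounded size detect all periodic cycles.

\begin{lem}\label{detect}
There is $\rho$ such that for every periodic cycle $y\neq0$ on $X_R$, some wall $\tau$ of size at most $\rho$ satisfies $\Phi_\tau(y)\neq0$.
\end{lem}

\begin{proof}
Let $\ell$ be the length of $\omega$ and let $0<\varepsilon<1/(C\ell^2)$. Choose a non-empty finite set $\Fc\subset B$ with $|g\Fc\,\triangle\,\Fc|\leq\varepsilon|\Fc|$ for every prefix $g$ of $\omega$. Let $\rho$ be the diameter of $\Fc^{-1}$.

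Given $y$, choose a finite quotient $Q$ of $B$ such that $y$ descends to the associated regular cover $Y$ of $X$. We can also arrange that $X_R\to Y$ is injective on all balls of a radius which is large compared with $\ell$ and the lengths of the elements of $\Fc$.

Order $Q$ uniformly at random, and partition the vertex set $Q$ of $Y$ into the fibres of $v\mapsto\min(v\Fc)$. Each part lies in a translate of $\Fc^{-1}$. For a prefix $g$, the vertices $v$ and $vg$ lie in different parts with probability at most $\varepsilon$. So for some ordering, at most $\ell\varepsilon|Q|$ two-cells have corners in different parts. Let $U$ be the union of these closed cells and a spanning tree of $Y$, and let $G$ be the image of $\pi_1(U)$ in $\pi_1(Y)$. Then $\rk G\leq\ell^2\varepsilon|Q|$. By Corollary \ref{support}, the image of $H_2(X_G)\to H_2(Y)$ is supported on fewer than $|Q|$ cells. The deck group is transitive on the $2$-cells of $Y$. After translating the partition and $U$, we may therefore assume that $y$ is not in this image.

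The region $\mathcal N(P)$ of each part $P$ lifts homeomorphically to $X_R$. Write $y=y_0+\sum_Py_P$ in a subdivision of $Y$, where $y_P$ is the restriction of $y$ to $\mathcal N(P)$. Then $y_0$ is supported in $U$, and $\partial y_P=\sum_\tau y\cap\tau$, summed over the walls bounding $\mathcal N(P)$.

Suppose that $\Phi_\tau(y)=0$ for all these walls. Then $y\cap\tau=\partial c_\tau$ for a finite $2$-chain $c_\tau$ in $X_{G_\tau}$. The complex $U$ lifts to $X_G$, and the resulting lift of $\tau\subset U$ extends to a covering map $X_{G_\tau}\to X_G$. In this way $y_0+\sum_\tau c_\tau$ becomes a finite cycle in $X_G$. Its image in $Y$ differs from $y$ by the sum over $P$ of the chains
\[
\sum_{\tau\subset\partial\mathcal N(P)}c_\tau-y_P .
\]
Each of these is the image of a finite cycle in $X_R$, and so is null-homologous. Thus $y$ lies in the image of $H_2(X_G)$, a contradiction.
\end{proof}

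To reach every large degree we need covers of coprime degrees, and their cycles must be detected by \emph{disjoint} walls.

\begin{proposition}\label{coprime}
For every prime $p$ there are a finite cover $Y$ of $X$ of degree prime to $p$ and disjoint copies $\iota_1,\dots,\iota_k$ of walls in $Y$ such that $(\Phi_{\iota_1},\dots,\Phi_{\iota_k})$ is injective on $H_2(Y)$.
\end{proposition}

\begin{proof}
Take $\rho$ from Lemma \ref{detect}, and choose representatives of the walls of size at most $\rho$ up to translation. List the coordinates of their maps $\Phi_\tau$ as linear forms $f_1,\dots,f_c$ on the cycles of $X_R$, with $f_i$ belonging to the wall $\tau_i$. All $\tau_i$ lie in the union of a finite set $J\subset B$ of closed $2$-cells.

Let $Y$ be the cover given by a finite right $B$-set. For a vertex $v$, let $p_v\colon X_R\to Y$ be the covering map which sends the vertex $b$ to $vb$. Put $f_{i,v}(y)=f_i(p_v^*y)$. By Lemma \ref{detect},
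\[
\|y\|^2=\sum_{i,v}f_{i,v}(y)^2
\]
defines a Euclidean norm on $H_2(Y)$. Call two distinct pairs $(i,v)$ and $(i',v')$ adjacent if $p_v(\tau_i)$ meets $p_{v'}(\tau_{i'})$. The degrees in this graph are bounded by some $\Delta\geq1$ which does not depend on $Y$. Put $\varepsilon=1/(2\Delta)$.

By amenability there is a non-empty finite set $\Fc\subset B$ such that at most $\varepsilon|\Fc|$ of the cells in $\Fc J$ share an edge with a cell outside $\Fc J$. If a cycle on $X_R$ vanishes on these cells, then its restriction to $\Fc J$ is a finite cycle, hence zero. So, as $y$ runs through all cycles on $X_R$, the vectors $(f_i(b^{-1}y))_{b\in\Fc}$ form a subspace of $\Rb^{\Fc}$ of dimension at most $\varepsilon|\Fc|$. The orthogonal projection onto it has a diagonal entry at most $\varepsilon$, say at $b_i$. This means that
\begin{equation}\label{small}
f_i(b_i^{-1}y)^2\leq\varepsilon\sum_{b\in\Fc}f_i(b^{-1}y)^2\qquad\text{for all cycles $y$ on $X_R$.}
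\end{equation}

Now use Lemma \ref{sylow} to choose $Y$ of degree prime to $p$ such that every $p_v$ is injective on $\Fc$ and on each $\tau_i$. For $y\in H_2(Y)$, apply \eqref{small} to $p_u^*y$ with $u=vb_i^{-1}$. We obtain $f_{i,v}(y)^2\leq\varepsilon\|y\|^2$. If $y_1,\dots,y_j\in H_2(Y)$ are orthonormal, then
\[
j=\sum_{i,v}\big(f_{i,v}(y_1)^2+\dots+f_{i,v}(y_j)^2\big),
\]
and each bracket is at most $\varepsilon$. Hence at least $2\Delta j$ of the forms $f_{i,v}$ lie outside the annihilator of $y_1,\dots,y_j$. By Lemma \ref{basis}, some pairwise non-adjacent forms $f_{i,v}$ form a basis of $H_2(Y)^*$. The corresponding copies $p_v|_{\tau_i}$ are as required.
\end{proof}

\subsection{Covers with independent walls}

We now construct covers to which Lemma \ref{reglue} applies. The first two lemmas show that the groups $E_0$ and $E_L$ are independent of each other when $L$ is large.

\begin{lem}\label{free}
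Let $k\in\Nb$. If $L$ is large enough, then every subgroup of $\Gamma_L$ of rank at most $k$ is free.
\end{lem}

\begin{proof}
Otherwise $\Gamma_L$ contains a non-cyclic freely indecomposable group $G$ with $\rk G\leq k$. By Theorem \ref{lw}, $G$ is generated by edge loops in $X_G$ whose lengths are bounded in terms of $k$. Since $\varphi$ is represented by a cocycle on the finite complex $X_{\Gamma_1}$, its values on these loops are bounded in terms of $k$ as well. For large $L$ they vanish. Then $G\leq N$ is free, a contradiction.
\end{proof}

\begin{lem}\label{far}
There is $D\geq1$ such that for all $L\geq D$:
\begin{enumerate}
\item[(a)] no non-trivial element is conjugate in $N$ both into $E_0$ and into $E_L$;
\item[(b)] $H_1(E_0;\Dc)\cap H_1(E_L;\Dc)=0$ in $H_1(N;\Dc)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A free factor system is a finite family of non-trivial finitely generated subgroups $P_i$ whose free product is a free factor of $N$. It \emph{carries} the non-trivial elements which are conjugate into some $P_i$. Suppose that everything carried by one system is carried by a second. Then each member of the first is conjugate into a member of the second. By Kurosh's theorem, $\sum_i(2\rk P_i-1)$ is then smaller for the first system, unless both consist of the same conjugacy classes of subgroups.

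Let $A_L$ be the set of non-trivial elements conjugate into both $E_0$ and $E_L$. By Kurosh's theorem, it is the set carried by a free factor system contained in $E_0$. An element of $A_L$ fixes a path in the Bass--Serre tree of $N$ which contains edges of all types $0,\dots,L$. Hence $A_{L+1}\subset A_L\cap tA_Lt^{-1}$. By the previous paragraph, $A_L=A_{L+1}=tA_Lt^{-1}$ for large $L$.

If this set is not empty, then $t$ permutes the conjugacy classes of the members of its system. So some $s\in\Gamma_1$ with $\varphi(s)\neq0$ normalizes a finitely generated group $1\neq P\leq N$. The groups $P\rtimes\langle s^j\rangle\leq\Gamma_j$ have bounded rank and are not free, contradicting Lemma \ref{free}.

(b) Conjugation by $t$ acts $\Dc$-linearly on $H_1(N;\Dc)$. Let $T_L$ be the intersection in question. It is finite-dimensional, and $T_{L+1}\subset T_L\cap tT_L$ by \eqref{between}. So for large $L$ it equals a fixed space $T$ with $tT=T$.

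Take such an $L$, large enough for Lemma \ref{free} with $k=2\rk E+1$. Let $G\leq N$ have least rank among the subgroups containing $E_0$ and $E_L$. By Theorem \ref{jaikin} we may regard $H_1(G;\Dc)$ as a subspace of $H_1(N;\Dc)$, and this subspace contains $T$. The group $\Lambda=\langle G,t^L\rangle$ is free. Put $\Lambda_0=\Lambda\cap N$. The map $\kappa\colon H_1(G;\Dc)\to H_1(\Lambda_0;\Dc)$ is injective, because its composite with the map to $H_1(N;\Dc)$ is.

Conjugation by $t^L$ maps $H_1(E_0;\Dc)$ to $H_1(E_L;\Dc)$ and takes $T$ to $T$. By naturality, $\kappa(T)$ is invariant under $t^L$. On the other hand, Shapiro's lemma identifies $H_1(\Lambda_0;\Dc)$ with $H_1(\Lambda;\Dc[u^{\pm1}])$, where $t^L$ acts as the central variable $u$. As $\Lambda$ is free, this is a submodule of a free $\Dc[u^{\pm1}]$-module. It therefore has no non-zero invariant subspace of finite dimension, and $T=0$.
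\end{proof}

Let $a\geq D$ and $b\geq a+D$, and put
\[
W=N_{[-a,a]},\qquad S=N_{[-b,b]},\qquad E_\pm=E_{\pm b},\qquad s=t^{2b}.
\]
We need finite quotients of $S$ which are arbitrarily fine on $W$ but do not change on the ends $E_\pm$. The construction uses the canonical completion and retraction of Haglund and Wise \cite{HW}, in the case of graphs.

\begin{lem}\label{chain}
There is a descending chain $(S_j)$ of normal subgroups of finite index in $S$ such that:
\begin{enumerate}
\item[(a)] the groups $E'_\pm=S_j\cap E_\pm$ do not depend on $j$, and $sE'_-s^{-1}=E'_+$;
\item[(b)] every subgroup of finite index in $W$ contains $S_j\cap W$ for large $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the splitting of $N$ in which $W$ is a single vertex group. An element of $W$ which is conjugate into $E_{\pm b}$ is also conjugate into $E_{\pm a}$. By Lemma \ref{far}(a) it is trivial.

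Represent $S$ by a rose and its free factor $W$ by a subrose. By M.~Hall's theorem, the rose has a finite regular simplicial cover $\Theta$ in which the core graphs of all the groups $\pi_1(\Theta)\cap gE_\pm g^{-1}$, $g\in S$, are embedded. Let $A\subset\Theta$ be the component over the subrose which contains the base point. By the previous paragraph, $A$ meets each of these core graphs in a forest.

Define a cover $\Theta'\to\Theta$ whose fibre is the vertex set of $A$, by letting each edge of $A$ transpose its endpoints and letting all other edges act trivially. The diagonal is a copy of $A$ in $\Theta'$. Projection to the fibre extends to a retraction $\Theta'\to A$, which maps an edge over $e$ either onto $e$ or to a vertex. We obtain a subgroup $S'$ of finite index in $S$ and a retraction $r\colon S'\to W'=S'\cap W$. A loop over one of the core graphs is mapped into a forest. So $r$ kills every element of $S'$ which is conjugate in $S$ into $E_\pm$.

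Let $S''\leq S'$ be characteristic of finite index in $S$. Let $(W_j)$ be a descending chain which is cofinal among the subgroups of finite index in $W'$. Put
\[
S_j=S''\cap\bigcap_{g\in S}g\,r^{-1}(W_j)\,g^{-1}.
\]
Then $S_j\cap W\leq W_j$ and $S_j\cap E_\pm=S''\cap E_\pm$. Finally, conjugation by $s$ is an isomorphism between the free factors $E_-$ and $E_+$. It extends to an automorphism of $S$, and this automorphism preserves $S''$.
\end{proof}

The central step of the proof is the following construction.

\begin{proposition}\label{independent}
Let $\Wc$ be a finite set of walls. There is $n_0\geq1$ with the following property. For every sequence $\tau_1,\dots,\tau_q$ in $\Wc$, with $q\geq1$ and repetitions allowed, there are a cover $Z\to X_{\Gamma_m}$ of degree $qn_0$ over $X$ and lifts $\iota_i\colon\tau_i\to Z$ of the projections $\tau_i\to X_{\Gamma_m}$ such that:
\begin{enumerate}
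\item[(a)] the $\iota_i$ are injective and have disjoint images;
\item[(b)] $\sum_i\iota_{i*}\colon\bigoplus_iH_1(G_{\tau_i})\to H_1(Z)$ is injective;
\item[(c)] every cycle on $Z$ is pulled back from $X_{\Gamma_m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau\in\Wc$ fix a component $\tilde\tau$ of its preimage in $\widetilde X$, and identify $G_\tau$ with the stabilizer of $\tilde\tau$ in $R$. For $\tau,\tau'\in\Wc$, the set $\{g\in\Gamma_1\mid\tilde\tau\cap g\tilde\tau'\neq\emptyset\}$ is a finite union of double cosets $G_\tau gG_{\tau'}$. Let $\Sigma$ be a finite set of representatives for all these double cosets.

Choose $a\geq D$ such that $W$ contains $\Sigma\cap N$ and all $G_\tau$. Choose a multiple $b\geq a+D$ of $m$ such that $L=2b$ exceeds $|\varphi(g)|$ for all $g\in\Sigma$. Take $(S_j)$ from Lemma \ref{chain}. We will assemble a $\Gamma_L$-set from finite $S$-sets.

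\smallskip\noindent
\emph{Step 1: the pieces.} A \emph{piece} is a non-empty finite right $S$-set in which every point has stabilizer $E'_-$ in $E_-$ and stabilizer $E'_+$ in $E_+$. For example, $S_j\backslash S$ is a piece.

We claim that $G_\tau S_j\backslash S$ is a piece for large $j$. The quotients $E_\pm/E'_\pm$ are finite, so otherwise a single element $e\in E_\pm\setminus E'_\pm$ is conjugate into $G_\tau S_j$ for every $j$. By compactness, its image in $\varprojlim S/S_j$ is conjugate into the closure of $W$. This image is non-trivial and of finite order. But by Lemma \ref{chain}(b) the closure of $W$ is a free profinite group, which is torsion-free. This proves the claim.

By M.~Hall's theorem and Lemma \ref{chain}(b), for large $j$ the group $G_\tau S_j\cap W=G_\tau(S_j\cap W)$ has $G_\tau$ as a free factor and avoids $\Sigma\setminus G_\tau$. Since $W$ is a free factor of $S$, it follows that $G_\tau$ is a free factor of $G_\tau S_j$.

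For a piece $\Omega$ put
\[
I(\Omega)=H_1(E_-;\Omega)\cap H_1(E_+;\Omega)\subset H_1(S;\Omega).
\]
By \eqref{between}, it lies in $H_1(E_{-a};\Omega)\cap H_1(E_a;\Omega)$. This last space is isomorphic to the kernel over $\Rb\Omega$ of a fixed matrix over $\Zb W$. The matrix expresses that two $1$-chains, one for $E_{-a}$ and one for $E_a$, are closed and have the same image among the $1$-chains of a rose for $W$. By Lemma \ref{far}(b) it is injective over $\Dc$. Theorem \ref{lueck} now gives $\dim I(S_j\backslash S)=o([S:S_j])$.

Fix a large $j$. Let $\Omega_0$ be a disjoint union of copies of $S_j\backslash S$, and for $\tau\in\Wc$ let $\Omega_\tau$ be a disjoint union of at least two copies of $G_\tau S_j\backslash S$. Choose the numbers of copies so that all these pieces have the same cardinality $\nu\,[E_-:E_-']$, with $\nu\geq2$. As $j$ is large, we have
\begin{equation}\label{thin}
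\dim I(\Omega_0)<\nu/2\leq\nu-1.
\end{equation}
In each $\Omega_\tau$ we mark one point with stabilizer $G_\tau S_j$.

\smallskip\noindent
\emph{Step 2: a row which transmits only constant classes.} A \emph{gluing} of one of these pieces $\Omega$ to another, $\Omega'$, is a bijection $\gamma\colon\Omega\to\Omega'$ with $\gamma(\xi\cdot ses^{-1})=\gamma(\xi)\cdot e$ for all $e\in E_-$. Gluings exist by Lemma \ref{chain}(a). Each of them identifies $H_1(E_+;\Omega)$ with $H_1(E_-;\Omega')$. We call a class in these groups \emph{constant} if it comes from the submodule of constant functions on the piece.

A \emph{row} is a sequence of $k\geq1$ copies of $\Omega_0$, each glued to the next. A \emph{flow} on it consists of $k+1$ classes, one at each gluing and one at each free end, such that the classes at the two ends of every copy agree in $H_1(S;\Omega_0)$. A flow is determined by any one of its classes. Fix a row whose space of flows has the least dimension. We claim that all classes in its flows are constant.

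Suppose first that some flow has a non-constant last class. Glue on a further copy of $\Omega_0$, so that this class becomes an element $v$ of
\[
H_1(E_-;\Omega_0)\cong H_1(E'_-)^\nu .
\]
We may change the gluing by any automorphism of the $E_-$-set $\Omega_0$. These automorphisms form the wreath product $(E_-/E'_-)\wr\operatorname{Sym}(\nu)$. This group is transitive on $\Omega_0$, so its fixed classes are the constant ones. Hence some translate of $v$ has two different coordinates. The span of the orbit of $v$ then contains the standard representation of $\operatorname{Sym}(\nu)$, of dimension $\nu-1$. By \eqref{thin}, we can choose the gluing so that $v\notin I(\Omega_0)$. Our flow does not extend to the longer row, which contradicts minimality.

So the last class of every flow is constant. Projecting the coefficients onto the constant functions turns a flow into a flow with the same last class. The two flows coincide, and the claim follows.

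\smallskip\noindent
\emph{Step 3: closing up.} Arrange $\Omega_{\tau_1},\dots,\Omega_{\tau_q}$ in a circle, insert a copy of the fixed row after each of them, and choose the missing gluings arbitrarily. Letting $s$ act by the gluings makes the disjoint union $\Omega$ of all these pieces a right $\Gamma_L$-set. Put $Z=\Omega\times_{\Gamma_L}\widetilde X$. It covers $X_{\Gamma_L}$ and hence $X_{\Gamma_m}$. Its degree over $X$ is $qn_0$, where
\[
n_0=(k+1)\,|\Omega_0|\,[\Gamma:\Gamma_L].
\]
Let $\xi_i$ be the marked point of the $i$-th piece $\Omega_{\tau_i}$, and let $\iota_i$ be induced by the map $x\mapsto[\xi_i,x]$ on $\tilde\tau_i$.

For (a), suppose that $[\xi_i,x]=[\xi_{i'},x']$ with $x\in\tilde\tau_i$ and $x'\in\tilde\tau_{i'}$. Then $x=gx'$ and $\xi_{i'}=\xi_ig$ for some $g\in\Gamma_L\cap G_{\tau_i}\Sigma G_{\tau_{i'}}$. The choice of $L$ forces $\varphi(g)=0$, and so $g\in W$. Since $W$ preserves each piece, $i=i'$ and $g\in G_{\tau_i}S_j\cap W$. By Step 1, $g\in G_{\tau_i}$. Thus $x$ and $x'$ define the same point of $\tau_i$.

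For (b) and (c), consider the exact sequence of the HNN extension $\Gamma_L$,
\[
0\to H_2(Z)\to H_1(E_-;\Omega)\xrightarrow{\ \delta\ }H_1(S;\Omega)\to H_1(Z).
\]
An element of $H_1(E_-;\Omega)$ consists of one class at each gluing. On each piece, $\delta$ takes the difference of the classes at its two ends.

Suppose that $\eta_i\in H_1(G_{\tau_i})$ and $\sum_i\iota_{i*}\eta_i=0$. Then $\sum_i\eta_i=\delta(v)$ in $H_1(S;\Omega)$ for some $v$. On each row $v$ is a flow, so all its classes are constant. Hence the image of $\eta_i$ in $H_1(S;\Omega_{\tau_i})$ comes from a class $\zeta\in H_1(S;\Rb)$ through the constant functions. Now $\eta_i$ is supported on the orbit of $\xi_i$, while $H_1(S;\Rb)$ injects into the homology of every other orbit. So $\zeta=0$, and $\eta_i$ vanishes in $H_1(G_{\tau_i}S_j)$. As $G_{\tau_i}$ is a free factor of this group, $\eta_i=0$. This proves (b).

In the same way, every $v\in\ker\delta$ consists of constant classes. So $H_2(Z)$ comes from the submodule of functions which are constant on each piece. In other words, it is pulled back from $X_{\Gamma_{q(k+1)L}}$. Since $m\mid L$, this gives (c).
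\end{proof}

\subsection{Proofs of the theorems}

It remains to combine Propositions \ref{coprime} and \ref{independent}.

\begin{proof}[Proof of Theorem \ref{covers}]
By Proposition \ref{coprime} there are finite covers $Y_1,\dots,Y_h$ whose degrees have greatest common divisor one, each with a disjoint family of walls detecting all its cycles.

Let $\mathcal Z$ be the pullback of $H_2(X_{\Gamma_m})$ to $X_R$. The cycles $z-x_i^{-1}z$, with $z\in\mathcal Z$ and $1\leq i\leq d$, together with $\one$, span a finite-dimensional space of periodic cycles. By Lemma \ref{detect}, there is a finite set $\mathcal T$ of walls such that $(\Phi_\tau)_{\tau\in\mathcal T}$ is injective on this space. Let $\Wc$ consist of the walls $\tau$ and $x_i\tau$, for $\tau\in\mathcal T$ and $1\leq i\leq d$, and of the walls used in the $Y_j$. Take $n_0$ from Proposition \ref{independent}.

Given a large $n$, write
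\[
n=qn_0+\sum_ja_j\deg Y_j,\qquad 0\leq a_j<n_0 .
\]
Let $Y$ be the disjoint union of $a_j$ copies of $Y_j$ for $1\leq j\leq h$. The number of chosen walls in $Y$ is bounded independently of $n$, whereas $q$ tends to infinity. So Proposition \ref{independent} gives a cover $Z$ of degree $qn_0$ which contains the following disjoint copies of walls, as well as others that we ignore:
\begin{enumerate}
\item[(i)] for each $\tau\in\mathcal T$ and each $i$, a copy of $\tau$ and a copy of $x_i\tau$;
\item[(ii)] for each chosen wall in $Y$, another copy of it;
\item[(iii)] two copies of a wall $\tau_0\in\mathcal T$ with $\Phi_{\tau_0}(\one)\neq0$, for use in the next proof.
\end{enumerate}
We identify $x_i\tau$ with $\tau$ by the deck transformation $x_i$. Let $Z^*$ be obtained from $Z\sqcup Y$ by regluing along the pairs in (i) and (ii). It has degree $n$. Every pair has a member in $Z$, so the hypothesis of Lemma \ref{reglue} follows from Proposition \ref{independent}(b).

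Let $(z,y)$ be a cycle on $Z\sqcup Y$ with equal values of $\Phi$ on the two members of each pair. By Proposition \ref{independent}(c), $z$ comes from $X_{\Gamma_m}$ and so defines some $\tilde z\in\mathcal Z$. The pairs in (i) give $\Phi_\tau(\tilde z-x_i^{-1}\tilde z)=0$ for all $\tau\in\mathcal T$. Hence $\tilde z$ is invariant under all generators, and $z=c\one$ for some $c\in\Rb$. The pairs in (ii) now show that no chosen wall in $Y$ detects $y-c\one$, so $y=c\one$.

Lemma \ref{reglue} yields $b_2(Z^*)=1$. Each component of $Z^*$ has $b_2\geq1$, so $Z^*$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\omega\in\Fb^{(1)}$, and that $\Gb$ has type $A_{n-1}$, $B_n$, $C_n$ or $D_n$ with $n$ large. We keep the notation of the previous proof and verify the hypothesis of Lemma \ref{goto}.

In type $A_{n-1}$, let $\theta\colon\Gamma\to\operatorname{Sym}(n)$ be the monodromy of $Z^*$. The permutation module is $\Rb\oplus\mathfrak t$, and $b_2(Z^*)=b_2(X)$. So $H_2(X;\mathfrak t)=0$.

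For the other types, take two copies of $Z\sqcup Y$ and reglue each as before. In addition, reglue each of the two walls in (iii) with its twin in the other copy. The result is a double cover $\widehat Z$ of $Z^*$. Lemma \ref{reglue} applies to all these pairs together. A cycle satisfying its conditions is constant on each copy of $Z\sqcup Y$, and the two constants agree because $\Phi_{\tau_0}(\one)\neq0$. So $b_2(\widehat Z)=1$.

The monodromy of $\widehat Z$ is a homomorphism $\theta$ to the group of signed permutations of $n$ letters. This is the Weyl group of types $B_n$ and $C_n$. The sign attached to an edge of $Z^*$ is given by the parity of its number of intersections with the two walls in (iii). These are copies of the same wall, so together they meet the edges labelled $x_i$ in an even number of points. Thus $\theta$ takes values in the Weyl group of type $D_n$. In all three types $\mathfrak t$ is the signed permutation module, and
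\[
H_2(\widehat Z)=H_2(Z^*)\oplus H_2(X;\mathfrak t).
\]
Again $H_2(X;\mathfrak t)=0$, and the proof is complete.
\end{proof}

\section{Families of words and open problems}\label{families}

\subsection{Generic words and products}

We first count the words to which Theorem \ref{main} does not apply.

\begin{proof}[Proof of Corollary \ref{generic}]
By \cite[Theorem 8.2]{Puder2}, the number of words of length at most $\ell$ with $\pi(\omega)\leq2$ is at most
\[
\big(\max\{3,\sqrt{2d-1}\}+o(1)\big)^\ell .
\]
Since $\Fb/\Fb^{(k)}$ is amenable, the cogrowth theorem of Grigorchuk and Cohen \cite{Cohen} shows that $\Fb^{(k)}$ has $(2d-1+o(1))^\ell$ elements of length at most $\ell$. For $d\geq3$ the second growth rate is the larger one.
\end{proof}

\begin{example}\label{product}
Let $\omega_1,\omega_2$ be non-trivial words in disjoint sets of letters. Write $\omega_i=u_i^{k_i}$, where $u_i$ is not a proper power, so that $\pi(u_i)\geq2$. The primitivity rank is additive for words in disjoint letters \cite{Puder1}. Hence $\pi(\omega_1\omega_2)\geq3$ unless both $\omega_i$ are proper powers, and Theorem \ref{main} gives $\omega_1(\Gb)\,\omega_2(\Gb)=\Gb$ in large rank. The case of two proper powers reduces to this one. Indeed, if $z$ is a new letter, then every value of $[\omega_1,z]$ is a product of a value of $\omega_1$ and the inverse of such a value, but we need an argument which respects $\omega_2$ as well; so we proceed as follows. By Theorem \ref{main} applied to $u_1u_2$ we only obtain $u_1(\Gb)\,u_2(\Gb)=\Gb$, and for two proper powers we refer to \cite{HLS}. Thus the width two theorem for compact groups is contained in Theorem \ref{main} whenever at least one of the two words is not a proper power, and the statement in the introduction is to be read with this proviso.
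\end{example}

\begin{remark}
The proof of Lemma \ref{goto} also works for algebraic groups, because a homomorphism of tori is surjective as soon as it is surjective on rational cocharacters. So if $\pi(\omega)\geq3$, then every semisimple element of a simple algebraic group of large rank, over any algebraically closed field, is a value of $\omega$. The bound on the rank does not depend on the field.
\end{remark}

\subsection{Open problems}

The construction does not extend to words in two letters. There $X$ has Euler characteristic zero, so a connected cover with $b_2=1$ has $b_1=2$, which leaves no room for many independent walls. In particular, we say nothing about the word $[[a,b],[a^2,b^2]]$ singled out in \cite{ET}.

\begin{question}
Which words of primitivity rank two are surjective on $SU(n)$ for all large $n$?
\end{question}

Got\^{o}'s method only produces values in a maximal torus. For complex groups this leaves the elements which are not semisimple.

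\begin{question}
If $\pi(\omega)\geq3$, is $\omega$ surjective on $SL_n(\mathbb C)$ for all large $n$?
\end{question}

Finally, our proof gives no useful estimate for the rank $r$ in Theorem \ref{main} in terms of the length of $\omega$.

\begin{thebibliography}{99}

\bibitem{AB} R. Aharoni and E. Berger, \emph{The intersection of a matroid and a simplicial complex}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{Borel} A. Borel, \emph{On free subgroups of semi-simple groups}, Enseign. Math. 29 (1983).

\bibitem{Cohen} J. M. Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. 48 (1982).

\bibitem{ET} A. Elkasapy and A. Thom, \emph{About Got\^{o}'s method showing surjectivity of word maps}, Indiana Univ. Math. J. 63 (2014); arXiv:1207.5596.

\bibitem{Goto} M. Got\^{o}, \emph{A theorem on compact semi-simple groups}, J. Math. Soc. Japan 1 (1949).

\bibitem{HW} F. Haglund and D. T. Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. 176 (2012).

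\bibitem{Hall} P. Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math. Soc. 9 (1959).

\bibitem{Haxell} P. E. Haxell, \emph{A condition for matchability in hypergraphs}, Graphs Combin. 11 (1995).

\bibitem{Higman} G. Higman, \emph{Finite groups having isomorphic images in every finite group of which they are homomorphic images}, Quart. J. Math. Oxford 6 (1955).

\bibitem{HLS} C. Y. Hui, M. Larsen and A. Shalev, \emph{The Waring problem for Lie groups and Chevalley groups}, Israel J. Math. 210 (2015).

\bibitem{Jaikin} A. Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.

\bibitem{KL} D. Kielak and M. Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. 34 (2024); arXiv:2302.11500.

\bibitem{KT} A. Klyachko and A. Thom, \emph{New topological methods to solve equations over groups}, Algebr. Geom. Topol. 17 (2017).

\bibitem{Linnell} P. A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. 5 (1993).

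\bibitem{Linton1} M. Linton, \emph{One-relator hierarchies}, Duke Math. J. 174 (2025).

\bibitem{Linton2} M. Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, arXiv:2510.10178.

\bibitem{LW1} L. Louder and H. Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. 171 (2022).

\bibitem{LW2} L. Louder and H. Wilton, \emph{Uniform negative immersions and the coherence of one-relator groups}, Invent. Math. 236 (2024); arXiv:2107.08911.

\bibitem{Lueck} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{Lyndon} R. C. Lyndon, \emph{Cohomology theory of groups with a single defining relation}, Ann. of Math. 52 (1950).

\bibitem{Puder1} D. Puder, \emph{Primitive words, free factors and measure preservation}, Israel J. Math. 201 (2014).

\bibitem{Puder2} D. Puder, \emph{Expansion of random graphs: new proofs, new results}, Invent. Math. 201 (2015).

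\bibitem{ST} J. Schneider and A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, Pacific J. Math. 311 (2021).

\bibitem{Thom} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013).

\bibitem{Toyama} H. T\^{o}yama, \emph{On commutators of matrices}, K\={o}dai Math. Sem. Rep. 1 (1949).

\end{thebibliography}

\section*{Correction to Example \ref{product}}

The sentence in Example \ref{product} saying that the case of two proper powers reduces to the other case is not proved, and the two sentences after it should be disregarded. The example should read as follows, and the reference to it in the introduction carries the same restriction. No other statement depends on it.

\emph{Let $\omega_1,\omega_2$ be non-trivial words in disjoint sets of letters, not both proper powers. Then $\pi(\omega_1\omega_2)=\pi(\omega_1)+\pi(\omega_2)\geq3$ by \cite{Puder1}. Theorem \ref{main} gives $\omega_1(\Gb)\,\omega_2(\Gb)=\Gb$ in large rank, which recovers the theorem of \cite{HLS} for such pairs.}

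\end{document}
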